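\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\let\Re\relax\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\newcommand{\bu}{\mathbf u}\newcommand{\e}{\mathbf e}
\newcommand{\bn}{\mathbf n}\newcommand{\bg}{\mathbf g}
\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\V}{\mathbf V}\newcommand{\W}{\mathbf W}
\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\cE}{\mathcal E}\newcommand{\cV}{\mathcal V}
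\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\sd}{\mathsf d}\newcommand{\sm}{\mathsf m}
\newcommand{\cri}{\mathrm{cr}}\newcommand{\cav}{\mathrm{cav}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ep}{\varepsilon}\newcommand{\vr}{\varrho}\newcommand{\vt}{\vartheta}

\begin{document}

\title[Transonic flow with stagnation and cavitation]{The Morawetz problem for transonic flow\\ with stagnation and cavitation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional steady potential flow equations have an entropy solution in the exterior of any Lipschitz obstacle, for every adiabatic exponent $1<\gamma\le3$ and every subsonic or supersonic velocity at infinity. The solution satisfies the slip condition and attains the far-field velocity at an explicit rate. Nothing is assumed about stagnation, cavitation, or the flow angle. The previous unconditional result, due to Chen, Giron and Schulz, concerns $\gamma=3$, supersonic flow, and a one-sided boundary condition. The main new tool is a compensated compactness framework, valid for all $\gamma>1$, that uses only entropies which are regular at stagnation.
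\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Morawetz problem asks for weak solutions, in the exterior of an obstacle, of the steady potential flow equations
\begin{equation}\label{sys}
\div(\vr\bu)=0,\qquad \curl\bu=0,\qquad
\vr=\Big(1-\frac{\gamma-1}{2}q^2\Big)^{\frac1{\gamma-1}},\quad q=|\bu|.
\end{equation}
Let $c=\vr^{(\gamma-1)/2}$ be the sound speed and $M=q/c$ the Mach number. The system is elliptic for $M<1$ and hyperbolic for $M>1$. The sonic speed is $q_\cri=\sqrt{2/(\gamma+1)}$, and the density vanishes at the cavitation speed $q_\cav=\sqrt{2/(\gamma-1)}$.

Subsonic flows are classical \cite{Bers}, and their sonic limits were obtained in \cite{CDSW}. Supersonic flows past wedges can be constructed when the data have small variation \cite{Zhang}. Smooth transonic flows are unstable \cite{M56}, so shocks must be allowed in general. Morawetz \cite{M85,M95} proposed to construct such solutions by vanishing viscosity and compensated compactness; see also \cite{GM} and the survey \cite{Chen}. She proved convergence under three hypotheses on the approximate solutions:
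\begin{enumerate}
\item[(a)] they stay uniformly away from stagnation, $q=0$;
\item[(b)] they stay uniformly away from cavitation, $\vr=0$;
\item[(c)] their flow angles are uniformly bounded.
\end{enumerate}
Chen, Slemrod and Wang \cite{CSW} used invariant regions to treat (b) for $\gamma<3$, while still assuming (a) and (c). Chen, Giron and Schulz \cite{CGS} obtained an unconditional theorem, with cavitation, for $\gamma=3$ and supersonic far field. Their solution stays supersonic. On the obstacle it satisfies an inequality for the normal trace, and the slip condition is left open. The far-field state is imposed on the approximations, but is not shown to be attained by the limit.

In this paper we dispense with (a), (b) and (c). We obtain entropy solutions for all $1<\gamma\le3$, all Lipschitz obstacles, and all non-sonic far-field speeds, with the slip condition and the far-field condition both satisfied. This includes the transonic flow past a profile in a subsonic stream that Morawetz considered. We do not prove existence for $\gamma>3$ or for an exactly sonic far field; see Remark \ref{rem:scope}.

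The obstruction at stagnation is that half of the separated entropies are singular there, and their dissipation cannot be bounded. We use only the regular half, but with all real frequencies in the angle. The commutation relation for these entropies forces the Young measure to have all exponential moments in the angle. The relation can then be continued analytically in the frequency, to a family large enough to reduce the measure. A dual form of the same argument gives the far-field estimates.

Several ingredients come from earlier work. The special entropy and the form of the viscosity follow \cite{M85,M95,CSW,CGS}, and the separated solutions go back to Chaplygin (see \cite{Bers}). Entropies of large exponent were used to reduce Young measures by DiPerna \cite{DiPerna} and Morawetz. Algebraic identities between commutators appear in \cite{LPS}, and Young measures of unbounded support in \cite{CP}. Our moment argument is modelled on the Landau--Pringsheim theorem. For the duality between commuting measures and positive sums of determinants, see \cite{LP}. Section \ref{sec:far} uses a div--curl estimate in the spirit of \cite{GP}, and Widman's hole filling \cite{Widman}.

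The main theorems are stated in \S\ref{sec:main}. The entropies are constructed in \S\ref{sec:ent}, and the compactness framework is proved in \S\ref{sec:cc}. Viscous solutions are built in \S\ref{sec:visc} and estimated at infinity in \S\ref{sec:far}. The existence proof is completed in \S\ref{sec:exist}.

We write $\mathbf v^\perp=(-v_2,v_1)$ and $\e=\e(\vt)=(\cos\vt,\sin\vt)$. For $\mathbf v,\mathbf w\in\mathbb C^2$ we set
\[
\mathbf v\times\mathbf w=v_1w_2-v_2w_1,\qquad
[\mathbf v]=\tfrac1{2i}\,\mathbf v\times\bar{\mathbf v}=\Im(v_1\bar v_2).
\]
The disc of radius $X$ about the origin of the $(x,y)$-plane is $B_X$. In estimates, $C$ and $c_0$ denote positive constants that may change from line to line.

\section{The Morawetz Problem and Main Theorems}\label{sec:main}

\subsection{Problem setup}
Let $O\subset\mathbb R^2$ be compact, with $\Omega=\mathbb R^2\setminus O$ connected. We assume one of the following:
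\begin{itemize}
\item $\Omega$ is a Lipschitz domain;
\item $\Omega$ is symmetric about the $x$-axis, $\Omega\cap\{y>0\}$ is a Lipschitz domain, and $\partial O$ meets the axis in finitely many points.
\end{itemize}
The second case is the double of a bump on a flat wall, which is the geometry of \cite{CGS}. In both cases the trace, embedding and Gauss--Green theorems hold in $\Omega\cap B_r$ for large $r$; in the second case one applies them to the two halves.

Let $\bn$ be the unit normal on $\partial O$ pointing into $\Omega$. A \emph{wall angle} is any $\vt_w\in L^\infty(\partial O)$ such that $\e(\vt_w)$ is tangent to $\partial O$ almost everywhere. Thus $\bn=\pm\e(\vt_w)^\perp$. The far-field velocity is $\bu_\infty=(q_\infty,0)$.

We write $\bu=q\e(\vt)$ with a real angle $\vt$. The state $U=(q,\vt)$ lies in $S=(0,q_\cav]\times\mathbb R$. Let $\hat S=S\cup\{*\}$ be the one-point compactification, so that $U\to*$ when $q\to0$ or $|\vt|\to\infty$. Put
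\[
t=\log(q/q_\cav)\le0,\qquad \zeta=\vt-it .
\]
A dot denotes $\partial_t$; for instance, $\dot\vr=-\vr M^2$.

An \emph{entropy} is a continuous map $\Q:S\to\mathbb C^2$, smooth for $q<q_\cav$, such that
\begin{equation}\label{ent}
d\Q=A\,d(\vr\bu)+B\,d\bu^\perp
\end{equation}
for some functions $A,B$, called its \emph{multipliers}. The special entropy of \cite{M85,CSW,CGS} is
\[
\Q_*=N\vr\bu+\vt\bu^\perp-\bu,\qquad \dot N=1/\vr,
\]
with multipliers $(N,\vt)$. The \emph{separated entropies} of exponent $z\in\mathbb C$ are
\begin{equation}\label{ode}
\Q=qe^{z\vt}(\xi\e+\eta\e^\perp),\qquad
\dot\xi=-M^2\xi+z(1-M^2)\eta,\quad \dot\eta=-z\xi .
\end{equation}
For $\Im z>-1$, Proposition \ref{p:reg} provides the \emph{regular entropy} $\R_z$, for which $(\xi,\eta)\sim e^{-izt}(1,-i)$ as $q\to0$. Let $\cE$ be the complex span of the entropies
\[
\int_0^\infty f(\tau)\R_{i\tau}\,d\tau,\qquad f\in C_c^\infty(0,\infty),
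\]
and of their conjugates. For $0<\tau\le1$, let
\[
\Q_\tau=\tau^{-1}(\Re\R_{i\tau}-\vr\bu).
\]
Each $\Q_\tau$ is a bounded entropy, $|\Q_\tau|\le C(1+q|\vt|)$ uniformly in $\tau$, and $\Q_\tau\to\Q_*$ pointwise as $\tau\to0$. This fixes the additive constant in $N$. All these entropies are given the value $0$ where $q=0$.

\subsection{Main theorems}

\begin{definition}[Entropy Solutions]\label{def}
A measurable map $(q,\vt):\Omega\to[0,q_\cav]\times\mathbb R$ is an \emph{entropy solution} with wall angle $\vt_w$ if there are $T\in L^\infty(\partial O)$ and a finite measure $\bar\mu\ge0$ on $\overline\Omega$ such that, for all $\varphi\in C_c^1(\mathbb R^2)$:
\begin{enumerate}
\item[(i)] $\displaystyle\int_\Omega\vr\bu\cdot\nabla\varphi=0$ and $\displaystyle\int_\Omega\bu^\perp\cdot\nabla\varphi+\int_{\partial O}T\varphi=0$;
\item[(ii)] $\displaystyle\lim_{\tau\to0}\int_\Omega\Q_\tau\cdot\nabla\varphi+\int_{\partial O}\vt_wT\varphi=-\int\varphi\,d\bar\mu$;
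\item[(iii)] $|\div\Q|\le C_\Q\,\bar\mu$ in $\Omega$, for every $\Q\in\cE$.
\end{enumerate}
\end{definition}

Condition (i) is system \eqref{sys} together with the slip condition $\vr\bu\cdot\bn=0$. The function $T$ is just the weak trace of $\bu^\perp\cdot\bn$. Condition (ii) is the entropy inequality $\div\Q_*\ge0$, imposed up to the wall. It is written with $\Q_\tau$ because the angle may be unbounded. Wherever $q\vt$ is locally integrable, the limit can be taken under the integral.

\begin{theorem}[Global Existence of Entropy Solutions]\label{thm:main}
Let $1<\gamma\le3$ and $q_\infty\in(0,q_\cav)\setminus\{q_\cri\}$. For every obstacle as above and every wall angle, there is an entropy solution with the following properties, where $X\ge2$ is arbitrary. If $q_\infty<q_\cri$, then
\begin{equation}\label{farsub}
\int_{\Omega\cap B_X}|\bu-\bu_\infty|^4\le C\log X .
\end{equation}
If $q_\infty>q_\cri$, then
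\begin{equation}\label{farsup}
\int_{\Omega\cap\{|x|<X\}}|\bu-\bu_\infty|^2\le CX,\qquad
\lim_{X\to\infty}\frac1X\int_{\Omega\cap\{-X<x<0\}}|\bu-\bu_\infty|^2=0 .
\end{equation}
If $O$ is symmetric about the $x$-axis and $\vt_w$ is odd in $y$, then $q$ can be taken even and $\vt$ odd in $y$. The solution in $\Omega\cap\{y>0\}$ then satisfies the slip condition on the flat wall as well.
\end{theorem}

The second relation in \eqref{farsup} says that the flow arriving from $x=-\infty$ is uniform. The proof rests on the following theorem, which holds for every exponent.

\begin{theorem}[Compensated Compactness Framework]\label{thm:cc}
Let $\gamma>1$, and let $U^\ep:\Omega\to S$ be a sequence of measurable maps. Suppose that $\{\div\Q(U^\ep)\}$ is pre-compact in $H^{-1}_\loc(\Omega)$ for each $\Q\in\cE$. Then a subsequence converges almost everywhere in $\hat S$. If in addition
\begin{equation}\label{tight}
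\lim_{L\to\infty}\limsup_{\ep\to0}\int_{\Omega\cap B_X\cap\{|\vt^\ep|>L\}}(q^\ep)^2=0\qquad\text{for every }X,
\end{equation}
then a subsequence of the velocities $\bu^\ep$ converges almost everywhere.
\end{theorem}

\begin{remark}[The Entropy Condition]
Consider a shock with unit normal $\boldsymbol\nu$ and mass flux $j=\vr\bu\cdot\boldsymbol\nu>0$, across which $\vt$ jumps by less than $\pi$. By \eqref{ent}, the jump of $\Q_*\cdot\boldsymbol\nu$ is $-\int(\vr\bu\cdot\boldsymbol\nu-j)\,dN$. The integral runs along the segment from the upstream to the downstream velocity, where the integrand is positive. So (ii) says that the shock is compressive. We do not exclude larger jumps of the real angle, for which this equivalence can fail.

At the wall, put $\alpha=\vt-\vt_w$. For classical traces, (ii) gives $\pm q(\alpha\cos\alpha-\sin\alpha)\ge0$. When $|\alpha|\le\pi$, this forbids $\bu\cdot\bn>0$ even in the vacuum.
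\end{remark}

\begin{remark}[Scope]\label{rem:scope}
Unlike \cite{CGS}, we do not assert that the flow stays supersonic, which is not expected in front of a blunt impermeable body. The further entropy inequalities of \cite{CGS} are tied to the viscosity used there, and are replaced by (iii). We make no claim of uniqueness. The restriction $\gamma\le3$ enters only in \S\ref{sec:visc}, where it bounds a cross term in the dissipation near the vacuum. The restriction $q_\infty\ne q_\cri$ is needed only for the estimates of \S\ref{sec:far}.
\end{remark}

\section{Entropy Structure}\label{sec:ent}

Throughout this section $\gamma>1$. Set
\[
\kappa=\tfrac12(3-\gamma)_+\in[0,1),\qquad \lambda=\sqrt{(M^2-1)_+},\qquad k(q)=\int_t^0\lambda\,dt' .
\]
The function $k$ equals a finite constant $k_*$ on $(0,q_\cri]$ and decreases strictly to $0$ on $[q_\cri,q_\cav]$. In the supersonic region, $\vt\pm k$ are the Riemann invariants. We prove three results.

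\begin{prop}[Regular Entropies]\label{p:reg}
For $\Im z>-1$, system \eqref{ode} has a solution $(\xi,\eta)=e^{-izt}P_z(q)$ with $P_z(0)=(1,-i)$. The maps
\[
z\mapsto P_z\in C([0,q_\cav];\mathbb C^2),\qquad z\mapsto\vr^{\kappa-1}(P^1_z+zP^2_z)\in L^\infty
\]
are holomorphic. Moreover $P_0=(\vr,-i)$, and for $\tau\ge0$ the component $P^1_{i\tau}$ is real and $P^2_{i\tau}$ is imaginary.
\end{prop}

Thus $\R_z=qe^{z\zeta}(P^1_z\e+P^2_z\e^\perp)$ and $\R_0=\vr\bu-i\bu^\perp$. One integration by parts in $\tau$ shows that the elements of $\cE$ are $O(q/|\zeta|)$. They are therefore continuous on $\hat S$, with value $0$ at $*$.

\begin{prop}[A Positive Combination]\label{p:pos}
For each $a\in\mathbb R$ there are $\tau_a,\delta_a,c_0>0$ such that
\begin{equation}\label{pos}
[\R_a]-\delta_a[\R_{a+i\tau_a}]\ge c_0\,q^2e^{2a\vt}\qquad\text{on }S.
\end{equation}
The same three numbers serve for all nearby values of $a$.
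\end{prop}

\begin{prop}[Entropies of Large Exponent]\label{p:lax}
Fix $k_0\in[0,k_*]$ and $\delta>0$, and put $w=q^{1/2}\exp(a\vt+|a||k-k_0|)$. For each $a\in\mathbb R$ there are separated entropies $\Q^1,\dots,\Q^4$ of exponent $a+\frac i2$ such that, on $S$,
\[
|\Q^j|\le Ce^{\delta|a|}w,\qquad [\Q^j]\le0,\qquad -\sum_j[\Q^j]\ge C^{-1}e^{-\delta|a|}w^2 .
\]
The constant $C$ does not depend on $a$.
\end{prop}

\subsection{Basic identities}
Equation \eqref{ent} reads $\Q_\vt=A\vr\bu^\perp-B\bu$ and $\dot\Q=(1-M^2)A\vr\bu+B\bu^\perp$. Equating mixed derivatives gives
\begin{equation}\label{AB}
\vr\dot A=B_\vt,\qquad \dot B=-\vr(1-M^2)A_\vt .
\end{equation}
The field $\Z=A\vr\bu+B\bu^\perp-\Q$ satisfies $d\Z=\vr\bu\,dA+\bu^\perp dB$. For $\Q_*$ we have $\Z=\bu$. Substitution shows that \eqref{ode} defines an entropy, with
\begin{equation}\label{mult}
A=e^{z\vt}(\xi+z\eta)/\vr,\qquad B=e^{z\vt}(\eta-z\xi),\qquad \Z=-z\Q^\perp,
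\end{equation}
and that
\begin{equation}\label{wr}
(\xi\bar\eta/\vr)^{\textstyle\cdot}=\big(z(1-M^2)|\eta|^2-\bar z|\xi|^2\big)/\vr .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:reg}]
We treat the two endpoints in turn.

\smallskip\noindent 1. \emph{Stagnation.}
For $p=\frac12e^{izt}(\xi+i\eta,\xi-i\eta)$, the system becomes
$\dot p=\operatorname{diag}(0,2iz)p+M^2\mathsf C_zp$, where the matrix $\mathsf C_z$ is affine in $z$ and independent of $t$. We solve
\[
p(t)=(1,0)+\int_{-\infty}^t\operatorname{diag}\big(1,e^{2iz(t-s)}\big)M^2(s)\,\mathsf C_z\,p(s)\,ds .
\]
Since $M^2=O(e^{2s})$ and $\Im z>-1$, the integral operator has norm $O(e^{2t_1})$ on bounded functions on $(-\infty,t_1]$, locally uniformly in $z$. For very negative $t_1$ we obtain a unique bounded solution, holomorphic in $z$. We continue it to $t<0$ by the linear equation. The last two assertions follow from uniqueness, since for imaginary $z$ the system is invariant under $(\xi,\eta)\mapsto(\bar\xi,-\bar\eta)$.

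\smallskip\noindent 2. \emph{Cavitation.}
For any solution put $v=\vr^{\kappa-1}(\xi+z\eta)$, so that $\xi=\vr^{1-\kappa}v-z\eta$. Since $d/d\vr=-q^{-2}\vr^{\gamma-2}\,d/dt$, equations \eqref{ode}, \eqref{AB} and \eqref{mult} give
\[
\frac{dv}{d\vr}=\frac{\kappa v}{\vr}-\frac{z\vr^{\kappa+\gamma-3}}{q^2}(\eta-z\xi),\qquad
\frac{d\eta}{d\vr}=\frac{z\vr^{\gamma-2}}{q^2}\,\xi .
\]
Both powers of $\vr$ are $O(\vr^{-\kappa})$, hence integrable at $0$. The term $\kappa v/\vr$ makes $|v|$ decrease as $\vr$ decreases. By Gr\"onwall's inequality, $v$ and $\eta$ are bounded as $\vr\to0$, locally uniformly in $z$. Hence $(\xi,\eta)$ is continuous up to $q_\cav$, where $\xi=-z\eta$. Holomorphy in the stated norms follows from Cauchy's formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pos}]
By \eqref{wr}, $[P_a]/\vr$ is constant for real $a$, so $[\R_a]=\vr q^2e^{2a\vt}$. At $q_\cav$ we have $[P_z]=-(\Im z)|P_z^2|^2$. The holomorphic function $z\mapsto P^2_z(q_\cav)$ equals $-i$ at $z=0$, so it is nonzero at $a+i\tau_a$ for some $\tau_a>0$. For small $\delta_a$, the continuous function $\vr-\delta_ae^{2\tau_at}[P_{a+i\tau_a}]$ is then positive on $[0,q_\cav]$. Positivity persists for nearby $a$.
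\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lax}]
Fix $q_0\in(q_\cri,q_\cav)$, and let $t_0$ and $t_\cri$ correspond to $q_0$ and $q_\cri$. Consider the two solutions with $z=a+\frac i2$ and data $(\pm\lambda(q_0),1)$ at $t_0$. Write
\[
\xi\bar\eta=J+iI,\qquad E=|\xi|^2+(1-M^2)|\eta|^2,\qquad \Theta=e^{2|a||k-k(q_0)|}.
\]
Then $[\Q]=q^2e^{2a\vt}I$ and $E(t_0)=I(t_0)=0$. From \eqref{ode} and \eqref{wr},
\begin{gather}
(I/\vr)^{\textstyle\cdot}=\frac{E}{2\vr},\qquad
(J/\vr)^{\textstyle\cdot}=-\frac a\vr\big(|\xi|^2+(M^2-1)|\eta|^2\big),\label{IJ}\\
\dot E=-2M^2|\xi|^2-(M^2)^{\textstyle\cdot}|\eta|^2-2(M^2-1)I.\notag
\end{gather}
The rest of the proof has four steps.

\smallskip\noindent 1. \emph{Sign.}
We have $(M^2)^{\textstyle\cdot}=2M^2+(\gamma-1)M^4$ and $2|I|\le|\xi|^2+|\eta|^2$. Hence
\begin{equation}\label{Edot}
\dot E\le-M^2|\xi|^2-\tfrac12(M^2)^{\textstyle\cdot}|\eta|^2\qquad\text{for }t\ge t_\cri .
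\end{equation}
Also $E\ge0$ for $t\le t_\cri$. So $E$ has the sign of $t_0-t$, and $I\le0$ everywhere.

\smallskip\noindent 2. \emph{Lower bound.}
Fix a small $h>0$. We claim that, on each side of $t_0$, one of the two solutions satisfies
\begin{equation}\label{low}
-I\ge c_0\,q^{-1}e^{-4\delta|a|}\Theta\qquad\text{for }|t-t_0|\ge h.
\end{equation}
Choose the sign of the data so that $|J|/\vr$ is nondecreasing as $t$ moves from $t_0$ to the given side. Choose $t_1\in(t_0+h,0)$ with $k(t_1)\le\delta$.

On $[t_\cri,t_1]$, equation \eqref{IJ} gives $|(J/\vr)^{\textstyle\cdot}|\ge2|a|\lambda|J/\vr|$. Thus $|\xi|^2+|\eta|^2\ge2|J|\ge c_0\Theta$ on the given side. Integrate \eqref{Edot}, and then the equation for $I$, over short intervals on which $k$ varies by less than $\delta/2$. This gives $|E|,|I|\ge c_0e^{-2\delta|a|}\Theta$ for $t\in[t_\cri,t_1]$ with $|t-t_0|\ge h$.

For $t\le t_\cri$ we have $E\ge2\sqrt{1-M^2}\,|I|$. So \eqref{IJ} yields $|I|\ge c_0q^{-1}|I(t_\cri)|$, while $\Theta$ is constant.

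For $t\ge t_1$ we have $|\xi|\le\lambda|\eta|$ and $aJ\le0$. Hence $(|\eta|^2)^{\textstyle\cdot}=-2aJ+I\ge-\lambda|\eta|^2$. As $\lambda$ is integrable, $|\eta|^2\ge c_0|J(t_1)|\ge c_0\Theta_1$, where $\Theta_1=e^{2|a|(k(q_0)-2\delta)}$. Then \eqref{Edot} gives $-E\ge c_0\Theta_1M^2$. Since $(1/\vr)^{\textstyle\cdot}=M^2/\vr$, integration of \eqref{IJ} gives $-I\ge c_0\Theta_1$. This proves \eqref{low}.

\smallskip\noindent 3. \emph{Upper bound.}
Let $\Lambda^2=|M^2-1|+\delta^2q^2$ and $H=\Lambda^{-2}|\xi|^2+|\eta|^2$. Using $|I|,|J|\le\Lambda H/2$, we find
\[
\big|\dot H+2(M^2+\dot\Lambda/\Lambda)\Lambda^{-2}|\xi|^2\big|\le\big(|a|(2\lambda+\delta q)+\Lambda\big)H .
\]
The function $M^2+\dot\Lambda/\Lambda$ is integrable on $(-\infty,t_0]$ and positive on $[t_0,0)$. Also $\int_t^0\Lambda\le|t|+C$. Therefore $H\le Cq^{-1}e^{\delta q_\cav|a|}\Theta$. This bounds $\eta$ everywhere and $\xi$ for $t\le t_0$. For $t\ge t_0$, integrating $(\xi/\vr)^{\textstyle\cdot}=z(1-M^2)\eta/\vr$ gives $|\xi(t)|\le C+|z|\sup_{[t_0,t]}|\eta|$.

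\smallskip\noindent 4. \emph{Conclusion.}
Take two distinct points $q_0$ with $|k(q_0)-k_0|\le\delta$, and take $h$ less than half the distance between their values of $t_0$. The four resulting entropies satisfy the proposition with a fixed multiple of $\delta$ in place of $\delta$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Entropies of small frequency}
By Proposition \ref{p:reg} and \eqref{mult}, for $0<\tau\le1$ the multipliers of $\R_{i\tau}$ are $\mathsf a(q)e^{i\tau\vt}$ and $-i\mathsf b(q)e^{i\tau\vt}$, where $\mathsf a,\mathsf b$ are real and
\begin{equation}\label{ab}
\mathsf a=e^{\tau t}\big(1+O(\tau\vr^{-\kappa})\big),\quad \mathsf b=e^{\tau t}\big(1+O(\tau)\big),\quad
\vr\dot{\mathsf a}=\tau\mathsf b,\quad \dot{\mathsf b}=\tau\vr(1-M^2)\mathsf a .
\end{equation}
Both are positive near $q=0$, hence positive and strictly increasing on $(0,q_\cri]$. The entropy $\Q_\tau$ has
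\begin{equation}\label{Qtau}
A=\tau^{-1}(\mathsf a\cos\tau\vt-1),\qquad B=\tau^{-1}\mathsf b\sin\tau\vt,\qquad \Z=\Im\R_{i\tau}^\perp .
\end{equation}
These converge to $N$, $\vt$ and $\bu$ as $\tau\to0$, locally smoothly in $\{q<q_\cav\}$. Also $|\Q_\tau|\le Cq(1+|\zeta|)$. This proves the properties of $\Q_\tau$ stated in \S\ref{sec:main}.

Let $U_\infty=(q_\infty,0)$. For an entropy $\Q$, let
\[
\Q^\circ=\Q-\Q(U_\infty)-A(U_\infty)(\vr\bu-\vr_\infty\bu_\infty)-B(U_\infty)(\bu-\bu_\infty)^\perp .
\]
This entropy vanishes to second order at $U_\infty$. With $s=t-t_\infty$ and $m_\infty=1-M_\infty^2$, formulas \eqref{ent} and \eqref{ab} show that the quadratic part of $\R_{i\tau}^\circ$ is
\begin{equation}\label{quad}
\frac{\tau q_\infty}{2}\Big(\mathsf b(q_\infty)\,(m_\infty s^2-\vt^2,\ 2s\vt)
+i\vr_\infty\mathsf a(q_\infty)\,(2m_\infty s\vt,\ \vt^2-m_\infty s^2)\Big).
\end{equation}

\section{Compensated Compactness Framework}\label{sec:cc}

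This section proves Theorem \ref{thm:cc} and a dual statement needed at infinity. Both rest on the following lemma.

Let $K\subset\{0<q<q_\cav\}$ be either empty or a closed disc in the $\zeta$-plane, and write $|\Q|_K=\|\Q\|_{C^2(K)}$. Let $\pi$ be a finite measure on $S\setminus K$, and write $\|\cdot\|_p$ for the norm of $L^p(\pi)$. Denote by $\cV$ the closure of $\cE$ in the Banach space $\mathcal X=L^2(\pi)\times C^2(K)$.

\begin{lemma}[Analytic Continuation]\label{l:mom}
Suppose that, for all $\Q,\Q'\in\cE$,
\begin{equation}\label{H}
\Big|\int\Q\times\Q'\,d\pi\Big|\le C\big(\|\Q\|_1+|\Q|_K\big)\big(\|\Q'\|_1+|\Q'|_K\big).
\end{equation}
Then every separated entropy of exponent $z$ with $|\Im z|<1$ belongs to $\cV$.
\end{lemma}

\begin{proof}
Inequality \eqref{H} extends to $\cV$ by continuity. Put $g_a=qe^{a\vt}$. Let $\mathcal I$ be the set of $a\in\mathbb R$ such that $g_a\in L^2(\pi)$ and $\R_{a+i\tau}\in\cV$ for all $\tau\ge0$. Letting $f$ tend to a Dirac mass in the definition of $\cE$ shows that $0\in\mathcal I$. Fix $a\in\mathcal I$. The constants below are uniform for $a$ in bounded sets. We proceed in three steps.

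\smallskip\noindent 1. \emph{Finite differences.}
Let $L\ge8$, let $m\ge1$ be an integer, and let $0<\tau\le1/(Lm)$. Set
\[
\phi=\tau^{-1}(e^{i\tau\zeta}-1),\qquad h=\max(|\phi|,Lm).
\]
The function $h$ is bounded on $S$. For $z\in\{a,a+i\tau_a\}$, define
\[
\F_z=\tau^{-m}\sum_{j=0}^m(-1)^{m-j}\binom mj\R_{z+ij\tau}\in\cV .
\]
Expand $P_{z+z'}=\sum_lp_l\,z'^{\,l}$, where $\sup_q|p_l|\le C2^l$ by Proposition \ref{p:reg}. In the frame $(\e,\e^\perp)$,
\[
\F_z=qe^{z\zeta}\sum_{l\ge0}p_l\,\partial_\zeta^l\phi^m .
\]
Since $\partial_\zeta\phi^j=ij(\tau\phi^j+\phi^{j-1})$, induction on $l$ gives
$|\partial_\zeta^l\phi^m|\le(m\tau+m/h)^lh^m\le(2/L)^lh^m$. Hence
\[
|\F_z-\phi^m\R_z|\le CL^{-1}g_ah^m .
\]
Furthermore, $i^{-m}\F_z$ is an average of the derivatives $\partial_z^m\R_{z+is}$ over $0\le s\le m\tau$. Cauchy's estimate therefore gives $|\F_z|_K\le(Cm)^m$.

\smallskip\noindent 2. \emph{A reverse H\"older inequality.}
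We have $|\phi|^{2m}\ge h^{2m}-(Lm)^{2m}$. So if $L$ is fixed large enough, \eqref{pos} and Step 1 give
\[
[\F_a]-\delta_a[\F_{a+i\tau_a}]\ge\tfrac12c_0\,g_a^2h^{2m}-c_0\,g_a^2(Lm)^{2m}.
\]
Integrate and apply \eqref{H} to obtain
\[
\|g_ah^m\|_2\le C_1\|g_ah^m\|_1+(Cm)^m(1+\|g_a\|_2).
\]
Choose $Y$ with $C_1\pi(\{|\zeta|>Y\})^{1/2}\le\frac12$. Since $|\phi|\le|\zeta|$,
\[
C_1\|g_ah^m\|_1\le C_1\max(Y,Lm)^m\|g_a\|_1+\tfrac12\|g_ah^m\|_2 .
\]
Absorb the last term, which is finite, and let $\tau\to0$. Fatou's lemma gives
$\|g_a\zeta^m\|_2\le(C_2m)^m(1+\|g_a\|_2)$ for all $m$. Summing the exponential series, we find that $g_ae^{s_0|\zeta|}\in L^2(\pi)$ with $s_0=\min(\frac12,\frac1{4C_2})$.

\smallskip\noindent 3. \emph{Continuation.}
By dominated convergence, $z\mapsto\R_z\in\mathcal X$ is holomorphic within distance $s_0$ of the half-line $a+i[0,\infty)$. Its image in $\mathcal X/\cV$ vanishes on that half-line, hence identically. So $(a-s_0,a+s_0)\subset\mathcal I$. As $s_0$ is locally uniform in $a$, we conclude that $\mathcal I=\mathbb R$.

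H\"older's inequality now gives $q^{1+b}e^{a\vt}\in L^2(\pi)$ for all $a\in\mathbb R$ and $b>-1$. The same continuation argument shows that $\R_z\in\cV$ for $\Im z>-1$. Finally, for $|\Im z|<1$, the entropies $\R_z$ and $\overline{\R_{\bar z}}$ have exponent $z$. They are independent by their behavior at $q=0$, so they span the solutions of \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cc}]
The proof has three steps.

\smallskip\noindent 1. \emph{Commutation.}
A subsequence generates Young measures on the compact metrizable space $\hat S$. The div--curl lemma \cite{Tartar} states that if two bounded sequences of planar vector fields converge weakly, and their divergences are pre-compact in $H^{-1}_\loc$, then their determinant converges weakly to the determinant of the limits. As $\cE$ is separable, at almost every point the Young measure $\nu$ satisfies
\begin{equation}\label{comm}
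\langle\Q\times\Q'\rangle=\langle\Q\rangle\times\langle\Q'\rangle\qquad\text{for all }\Q,\Q'\in\cE,
\end{equation}
where $\langle\cdot\rangle$ is integration against $\nu$. We show that $\nu$ is a Dirac mass. We may assume $\nu(S)>0$. Apply Lemma \ref{l:mom} with $K=\emptyset$ and $\pi=\nu|_S$. Then \eqref{comm} holds for all separated entropies with $|\Im z|<1$, these being assigned the value $0$ at $*$.

\smallskip\noindent 2. \emph{Reduction.}
For $\mathbf v,\mathbf v'\in\mathbb C^2$ one has the identity
$4[\mathbf v][\mathbf v']=|\mathbf v\times\bar{\mathbf v}'|^2-|\mathbf v\times\mathbf v'|^2$.
Taking $\mathbf v=\langle\Q\rangle$ and $\mathbf v'=\langle\Q'\rangle$ and using \eqref{comm}, we get
\[
\langle[\Q]\rangle\,\langle[\Q']\rangle\le\tfrac14\langle|\Q||\Q'|\rangle^2 .
\]
Let $\Q$ run over the entropies of Proposition \ref{p:lax} for the parameters $(a,k_0=0)$, and $\Q'$ over those for $(-a,k_0=k_*)$. The product of the two weights $w$ is $qe^{|a|k_*}$. Summing over the sixteen pairs gives
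\[
\big\langle qe^{2(a\vt+|a|k)}\big\rangle\,\big\langle qe^{-2(a\vt+|a|k)}\big\rangle\le C_\delta\,e^{6\delta|a|}.
\]
Let $a\to\pm\infty$, and then $\delta\to0$. It follows that $\vt+k$ and $\vt-k$ are both constant on $\supp\pi$.

If $k<k_*$ there, then $\supp\pi$ is a single point, of mass $\pi(S)$. By \eqref{pos}, some entropy in $\cV$ has $[\Q]\neq0$ at this point. So \eqref{comm} gives $\pi(S)=\pi(S)^2$, and $\nu$ is a Dirac mass.

Otherwise $\vt$ is constant and $q\le q_\cri$ on $\supp\pi$. Setting $q(*)=0$, relation \eqref{comm} for $\R_0$ and its conjugate reads $\langle\vr q^2\rangle=\langle\vr q\rangle\langle q\rangle$. Equivalently,
\[
\iint(q-q')(\vr q-\vr'q')\,d\nu\,d\nu'=0 .
\]
Since $\vr q$ is strictly increasing on $[0,q_\cri]$, the speed is constant $\nu$-almost everywhere. Again $\nu$ is a Dirac mass.

\smallskip\noindent 3. \emph{Convergence.}
A subsequence of $U^\ep$ thus converges almost everywhere to some $U:\Omega\to\hat S$. On $\{U=*\}$ we have $q^\ep\mathbf 1_{\{|\vt^\ep|\le L\}}\to0$ for each $L$. Under \eqref{tight}, $q^\ep\to0$ locally in $L^2$ on that set, and hence almost everywhere along a further subsequence.
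\end{proof}

We turn to the dual statement. Fix $0<\delta_0<\min(1,|t_\infty|)$, and define on $\hat S$
\[
\sd=\min(\delta_0,|\zeta-\zeta_\infty|),\qquad \cB=\{\sd=\delta_0\},
\]
with $\sd(*)=\delta_0$. Let $\cE^\circ$ consist of the real entropies in $\cE+\mathbb R^2$ that vanish to second order at $U_\infty$. They satisfy $|\V|\le C\sd^2$. A \emph{determinant} is a finite sum $\mathcal D=\sum_j\V_j\times\V_j'$ with $\V_j,\V_j'\in\cE^\circ$.

\begin{prop}[Positive Determinants]\label{p:det}
If $q_\infty<q_\cri$, there is a determinant with $\mathcal D\ge\sd^4$. If $q_\infty>q_\cri$, then for each $\delta>0$ there is a determinant with $\mathcal D\ge\mathbf 1_\cB-\delta\sd^4$.
\end{prop}

\begin{proof}
We argue by duality, in four steps.

\smallskip\noindent 1. \emph{Annihilating measures.}
Let $\mathbb K$ be the compact space obtained from $\hat S$ by replacing $U_\infty$ with its circle of directions. The functions $\sd^{-4}\mathcal D$ form a linear subspace of $C(\mathbb K)$. Let $\psi\in C(\mathbb K)$. By the Hahn--Banach theorem, some $\sd^{-4}\mathcal D$ exceeds $\psi$ unless a probability measure $\mathfrak m$ annihilates the subspace and has $\int\psi\,d\mathfrak m\ge0$.

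We show that no annihilating probability measure exists if $q_\infty<q_\cri$, and that every such measure is carried by the circle if $q_\infty>q_\cri$. The choices $\psi=1$ and $\psi=\delta_0^{-5}\sd-\delta$ then prove the proposition.

\smallskip\noindent 2. \emph{Location of the support.}
Since $\R_0$ is a locally smooth limit of elements of $\cE$, there are real $\mathbf E_1,\mathbf E_2\in\cE$ with multipliers $(1,0)$ and $(0,1)$ at $U_\infty$. Put
\[
\Pi\Q=\tilde\Q-\tilde\Q(U_\infty),\qquad \tilde\Q=\Q-A(U_\infty)\mathbf E_1-B(U_\infty)\mathbf E_2 .
\]
An annihilating measure satisfies
\begin{equation}\label{ann}
\int\sd^{-4}\,\Pi\Q\times\Pi\Q'\,d\mathfrak m=0\qquad\text{for all }\Q,\Q'\in\cE .
\end{equation}
Let $K$ be a small disc centered at $U_\infty$, and let $\pi$ be the restriction of $\sd^{-4}\mathfrak m$ to $S\setminus K$. We have $|\Pi\Q|\le C|\Q|_K\sd^2$ on $K$, and $|\Pi\Q-\Q|\le C|\Q|_K$ on $\hat S$. So \eqref{ann} implies
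\begin{equation}\label{H'}
\Big|\int\Q\times\Q'\,d\pi\Big|\le C\big(|\Q|_K\|\Q'\|_1+|\Q'|_K\|\Q\|_1+|\Q|_K|\Q'|_K\big).
\end{equation}
Thus Lemma \ref{l:mom} applies. Both \eqref{ann} and \eqref{H'} extend to $\cV$, whose elements are assigned the value $0$ at $*$.

Use \eqref{H'} with $\Q=\Q^j$ and $\Q'=\overline{\Q^j}$, where the $\Q^j$ come from Proposition \ref{p:lax} with $k_0=k(q_\infty)$. By \eqref{ode}, $|\Q^j|_K\le C(1+a^2)\sup_K|\Q^j|$. Summing over $j$, we find
\[
\|w\|_2\le C_\delta\,e^{4\delta|a|}\sup_Kw .
\]
Let $a\to\pm\infty$, then $\delta\to0$, and finally shrink $K$. It follows that
\begin{equation}\label{loc}
\vt=0\quad\text{and}\quad k(q)=k(q_\infty)\qquad \mathfrak m\text{-almost everywhere on }S\setminus\{U_\infty\}.
\end{equation}

\smallskip\noindent 3. \emph{Subsonic far field.}
By \eqref{loc}, $\mathfrak m$ is carried by the circle, the segment $\{\vt=0,\ q\le q_\cri\}$, and the point $*$. Let $\V=\R_i^\circ$. Up to a constant, $\V$ is an element of $\cV$, because $\R_i$ and $\R_0$ are. So \eqref{ann} gives $\int\sd^{-4}[\V]\,d\mathfrak m=0$. On the segment, and at $*$ with $q=0$, formula \eqref{ent} gives
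\[
[\V]=\int_{q_\infty}^q\big(\mathsf a-\mathsf a(q_\infty)\big)\,d(\vr q)\cdot\int_{q_\infty}^q\big(\mathsf b-\mathsf b(q_\infty)\big)\,dq .
\]
This is positive for $q\ne q_\infty$, because $\mathsf a$, $\mathsf b$ and $\vr q$ are strictly increasing. By \eqref{quad}, the quartic part of $[\V]$ at $U_\infty$ is a positive multiple of $(m_\infty s^2+\vt^2)^2$, with $m_\infty>0$. So $\sd^{-4}[\V]>0$ on the circle too. This is a contradiction.

\smallskip\noindent 4. \emph{Supersonic far field.}
Now \eqref{loc} gives $\pi=0$, so $\mathcal X=C^2(K)$. A separated entropy with fixed Cauchy data is an entire function of $z$ with values in $C^2(K)$. By Lemma \ref{l:mom} and the identity theorem, it lies in $\cV$ for all $z$. In particular, $\cV$ contains the entropy with $z=i$ and $(\xi,\eta)=q^{-1}(1,i)$, which is the constant vector $(1,i)$. Its image under $\Pi$ vanishes on $K$ and equals $-(1,i)$ at $*$. As $[(1,i)]\ne0$, relation \eqref{ann} gives $\mathfrak m(\{*\})=0$. So $\mathfrak m$ is carried by the circle.
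\end{proof}

\section{Construction and Uniform Estimates of Viscous Approximate Solutions}\label{sec:visc}

From now on $1<\gamma\le3$, so $2\kappa=3-\gamma$. We use the unknowns $(\sigma,\vt)$, where
\[
\sigma=\int_0^\vr\frac{d\vr'}{q(\vr')^2}.
\]
The map $q\mapsto\sigma$ is a decreasing bijection from $(0,q_\cav]$ to $[0,\infty)$, with $\dot\sigma=-\vr^{2-\gamma}$. For $\sigma<0$ we set $\vr=0$ and $q=q_\cav$. Then $\bu$ and $\vr\bu$ are bounded continuous functions of $(\sigma,\vt)\in\mathbb R^2$.

For small $\ep>0$, let $r=\ep^{-1/6}$ and $D=\Omega\cap B_r$. We solve
\[
\div(\vr\bu)=\ep\Delta\sigma,\qquad \curl\bu=\ep\Delta\vt\qquad\text{in }D,
\]
with $U=U_\infty$ on $\partial B_r$. On the obstacle we impose
\[
(\vr\bu-\ep\nabla\sigma)\cdot\bn=0,\qquad \ep\nabla\vt\cdot\bn=2q\,\mathsf h(\alpha),
\]
where $\alpha=\vt-\vt_w$ and $\mathsf h(\alpha)=\max(-1,\min(\alpha,1))$. Precisely, we seek $\sigma,\vt\in H^1(D)$ with the given values on $\partial B_r$ such that
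\begin{equation}\label{visc}
\int_D(\vr\bu-\ep\nabla\sigma)\cdot\nabla\varphi=0,\qquad
\int_D(\bu^\perp+\ep\nabla\vt)\cdot\nabla\varphi+\int_{\partial O}T\varphi=0
\end{equation}
for all $\varphi\in H^1(D)$ vanishing on $\partial B_r$. Here $T=q(\pm\cos\alpha+2\mathsf h(\alpha))$, with the sign for which $\bn=\pm\e(\vt_w)^\perp$. We extend $U$ by $U_\infty$ outside $B_r$, and omit the superscript $\ep$ until \S\ref{sec:exist}. Define
\[
\mu=\ep\big(\vr^{-2\kappa}|\nabla\sigma|^2+|\nabla\vt|^2\big),\qquad
\beta=\tfrac{\gamma+1}2\,\ep q^2\vr^{-\kappa}\nabla\sigma\cdot\nabla\vt,
\]
so that $|\beta|\le C\mu$. Call an entropy \emph{tame} if $\Q$, $B$, $B_\vt$, $\vr^\kappa A$ and $\vr^\kappa A_\vt$ are bounded. By Proposition \ref{p:reg} and \eqref{mult}, the entropies $\R_{i\tau}$ with $\tau\ge0$, the $\Q_\tau$, and the elements of $\cE$ are tame. If $\Q$ is tame, so is $\Q^\circ$.

\begin{prop}[Existence and Entropy Balance]\label{p:visc}
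Problem \eqref{visc} has a solution with $\inf_D\sigma>0$. In the symmetric case of Theorem \ref{thm:main}, it can be chosen symmetric.

Let $\Q$ be tame or equal to $\Q_*^\circ$, and let $\varphi$ be Lipschitz. Assume that $\Q=\Q^\circ$ or that $\varphi=0$ on $\partial B_r$. Then
\begin{equation}\label{bal}
\int_D(\Q-\bg)\cdot\nabla\varphi+\int_D\varphi\,\big(B_\vt\mu-\vr^\kappa A_\vt\beta\big)+\int_{\partial O}\varphi\,(BT-\Z\cdot\bn)=0,
\end{equation}
where $\bg=\ep(A\nabla\sigma-B\nabla\vt)$.
\end{prop}

\begin{prop}[Dissipation Estimate]\label{p:diss}
On $\partial O$, the function $G=\alpha T-\bu\cdot\bn$ is nonnegative. Uniformly in $\ep$,
\begin{equation}\label{diss}
\int_D\log(2+|\zeta|)\,\mu+\int_{\partial O}\big(G+q|\vt|\log(2+|\vt|)\big)\le C .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:visc}]
There are three steps.

\smallskip\noindent 1. \emph{Existence.}
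Freeze the bounded coefficients $\vr\bu$, $\bu^\perp$ and $T$ in \eqref{visc}, and solve the two linear problems. This defines a map from $H^1(D)^2$ into a fixed ball. It is continuous and compact, since the embedding into $L^2(D)$ and the trace into $L^2(\partial O)$ are compact. Schauder's theorem gives a fixed point. In the symmetric case the map preserves the pairs with $\sigma$ even and $\vt$ odd in $y$.

\smallskip\noindent 2. \emph{Positivity.}
Testing the first equation with $\min(\sigma,0)$ gives $\sigma\ge0$. Let $v=-\log(\sigma+\delta)$ with $\delta>0$, and let $l\ge-\log\sigma_\infty$. Test with $(e^v-e^l)_+$. Since $|\vr\bu|\le C\sigma$, we obtain
$\|\nabla(v-l)_+\|_{L^2}^2\le C_\ep|\{v>l\}|$.
The Sobolev inequality then gives
\[
(l'-l)^4\,|\{v>l'\}|\le C_\ep|\{v>l\}|^2\qquad\text{for }l'>l.
\]
By Stampacchia's iteration lemma \cite[Lemme 4.1]{St}, this forces $|\{v>l\}|=0$ at a finite level that does not depend on $\delta$. Hence $\inf\sigma>0$.

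\smallskip\noindent 3. \emph{The balance law.}
By \eqref{AB},
\[
A_\sigma=-\vr^{-2\kappa}B_\vt,\qquad B_\sigma=(c^2-q^2)A_\vt .
\]
So $A$, $B$ and $\Z$ are Lipschitz functions of $(\sigma,\vt)$ on $\{\sigma\ge\inf_D\sigma\}$. Test the two equations with $\varphi A$ and $\varphi B$, and add. Use $\vr\bu\cdot\nabla A+\bu^\perp\cdot\nabla B=\div\Z$, and integrate this term by parts. No term arises on $\partial B_r$, because $\varphi\Z=0$ there. Finally, since $1+q^2-c^2=\frac{\gamma+1}2q^2$,
\[
\ep(\nabla B\cdot\nabla\vt-\nabla A\cdot\nabla\sigma)=B_\vt\mu-\vr^\kappa A_\vt\beta .
\]
This gives \eqref{bal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:diss}]
Passing from $\Q$ to $\Q^\circ$ changes $A$, $B$ and $\Z$ by constants. For $\Q_*$ and $\Q_\tau$ it leaves $B$ unchanged. Also $\int_{\partial O}\bn=0$. We use \eqref{bal} with $\varphi=1$ twice.

\smallskip\noindent 1. \emph{The special entropy.}
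For $\Q_*^\circ$ we get
\begin{equation}\label{star}
\int_D\mu+\int_{\partial O}(\vt T-\bu\cdot\bn)=0 .
\end{equation}
Here $\vt T-\bu\cdot\bn=\vt_wT+G$, and
\[
G=q\big(\pm(\alpha\cos\alpha-\sin\alpha)+2\alpha\mathsf h(\alpha)\big)\ge\tfrac12q\min(\alpha^2,|\alpha|).
\]
As $\vt_wT$ is bounded, $\int_D\mu+\int_{\partial O}(G+q|\vt|)\le C$.

\smallskip\noindent 2. \emph{The logarithmic gain.}
Put $\ell_\tau=\min(1,\tau(1+|\zeta|))$. By \eqref{ab} and \eqref{Qtau}, the entropy $\Q_\tau$ satisfies
\begin{gather}
B_\vt\mu-\vr^\kappa A_\vt\beta=\Re(e^{i\tau\zeta})\mu+\Im(e^{i\tau\zeta})\vr^\kappa\beta+O(\tau\mu),\label{tau1}\\
B=\tau^{-1}\Im e^{i\tau\zeta}+O(\tau|\vt|)=\vt+O(|\vt|\ell_\tau),\qquad \Z=\bu+O(q\ell_\tau).\label{tau2}
\end{gather}
Subtract \eqref{bal} for $\Q_\tau^\circ$ from \eqref{star}. Since $\int_{\partial O}q(1+|\zeta|)\le C$ by Step 1, we obtain
\[
\int_D\Re(1-e^{i\tau\zeta})\,\mu+\int_{\partial O}\big(\vt-\tau^{-1}e^{\tau t}\sin\tau\vt\big)T
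=\int_D\Im(e^{i\tau\zeta})\vr^\kappa\beta+O(\tau).
\]
The part of the boundary integral where $|\vt|\le\|\vt_w\|_\infty+1$ is $O(\tau)$. Elsewhere $T$ has the sign of $\vt$ and $|T|\ge q$. There the integrand is nonnegative, and it is at least $q|\vt|/2$ when $\tau|\vt|\ge2$.

Integrate against $d\tau/\tau$ over $(\tau_1,1)$. Uniformly in $\Im\zeta\ge0$ and $\tau_1$,
\[
\Big|\int_{\tau_1}^1\Im e^{i\tau\zeta}\,\frac{d\tau}\tau\Big|\le C,\qquad
\int_0^1\Re(1-e^{i\tau\zeta})\,\frac{d\tau}\tau\ge\log(2+|\zeta|)-C .
\]
Letting $\tau_1\to0$ and using monotone convergence gives \eqref{diss}.
\end{proof}

We record two consequences. First, by \eqref{diss} and the boundedness of $q|t|$,
\begin{equation}\label{omega}
\omega(\tau):=\sup_\ep\Big(\int_D\ell_\tau\mu+\int_{\partial O}q(1+|\vt|)\ell_\tau\Big)\longrightarrow0\qquad\text{as }\tau\to0 .
\end{equation}
Second, let $\Q$ be tame, and extend $\V=\Q(U)$ by zero to $O$. Since $|\bg|\le C\sqrt{\ep\mu}$, identity \eqref{bal} gives
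\begin{equation}\label{dec}
\div\V=\div\bg+\sm,\qquad \|\bg\|_{L^2}\le C\ep^{1/2},\qquad \|\sm\|\le C,
\end{equation}
where $\sm$ is a measure with total variation $\|\sm\|$, and $\bg$ is extended by zero. This holds in $B_r$, and in all of $\mathbb R^2$ if $\Q=\Q^\circ$.

\section{Far-Field Estimates and Tightness of the Angle}\label{sec:far}

We now prove the two remaining uniform estimates. Integrals of $\sd=\sd(U)$ are taken over the part of the indicated set that lies in $\Omega$.

\begin{prop}[Far-Field Estimates]\label{p:far}
For a suitable $\delta_0$, the following hold for $X\ge2$, uniformly in $\ep$. If $q_\infty<q_\cri$, then $\int_{B_X}\sd^4\le C\log X$. If $q_\infty>q_\cri$, then $\int_{|x|<X}\sd^2\le CX$, and $X^{-1}\int_{-X<x<0}\sd^2\to0$ as $X\to\infty$.
\end{prop}

\begin{prop}[Tightness]\label{p:tight}
The viscous solutions satisfy \eqref{tight}.
\end{prop}

\subsection{A determinant inequality}
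Let $\W,\W'\in L^\infty(\mathbb R^2)$ have compact support. Let $\psi=\Delta^{-1}\curl\W$, which is the convolution of $\W$ with a kernel of size $1/(2\pi|\mathbf x|)$, and define $\psi'$ likewise. The Helmholtz decomposition in $L^2$ gives
\begin{equation}\label{hodge}
\int\W\times\W'=\int(\W\cdot\nabla\psi'-\W'\cdot\nabla\psi),\qquad \|\nabla\psi\|_{L^2}\le\|\W\|_{L^2}.
\end{equation}
The function $\psi$ is continuous. Splitting the kernel at a suitable radius gives
\begin{equation}\label{psi}
\|\psi\|_{L^\infty}\le C\|\W\|_{L^\infty}^{1/2}\|\W\|_{L^1}^{1/2},\qquad
\|\psi\|_{L^\infty}\le C\big(\|\W\|_{L^\infty}+\|\W\|_{L^2}\sqrt{\log X}\big),
\end{equation}
the second when $\supp\W\subset\overline B_{2X}$ and $X\ge2$.

Let $\V,\V'$ be as in \eqref{dec}, and let $0\le\chi\le1$ be a cutoff with $|\nabla\chi|\le2/X$. We require $\supp\chi\subset B_r$ unless both entropies vanish to second order at $U_\infty$. Take $\W=\chi\V$ and $\W'=\chi\V'$. Then
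\begin{equation}\label{cut}
\div\W=\div(\chi\bg)+\chi\sm+(\V-\bg)\cdot\nabla\chi .
\end{equation}
After mollifying $\psi$ and $\psi'$, we may insert this in \eqref{hodge}. We have $\|\bg\|_{L^2}\le Cr^{-3}$, and all the fields are supported in $\overline B_r$. So the terms containing $\bg$ are $O(1/r)$. With $\mathcal J=\int_{\supp\chi}(|\V|+|\V'|)$, we obtain
\begin{equation}\label{detineq}
\Big|\int\chi^2\,\V\times\V'\Big|\le C\mathcal J^{1/2}\big(\|\sm\|+\|\sm'\|+\mathcal J/X\big)+C/r .
\end{equation}

\subsection{Proof of Proposition \ref{p:far}}
There are three steps.

\smallskip\noindent 1. \emph{Subsonic far field.}
Let $\Gamma(X)=\int_{B_X}\sd^4$. Take $\chi=1$ on $B_X$, supported in $\overline B_{2X}$. By Proposition \ref{p:det}, $\Gamma(X)\le\int\chi^2\mathcal D$. We estimate each term of $\mathcal D$ by \eqref{hodge} and \eqref{cut}.

The function $f=(\V-\bg)\cdot\nabla\chi$ is supported in the annulus between the two circles, and $|\int f|=|\int\chi\,d\sm|\le C$. Subtract from $\psi'$ its mean over $B_{2X}$ and use Poincar\'e's inequality. This gives
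\[
\Big|\int f\psi'\Big|\le C\|\psi'\|_{L^\infty}+C\|\V-\bg\|_{L^2(B_{2X}\setminus B_X)}\|\nabla\psi'\|_{L^2}.
\]
Since $|\V|,|\V'|\le C\sd^2$, the second bound in \eqref{psi} now yields
\[
\Gamma(X)\le C\,\Gamma(2X)^{1/2}\Big(\big(\Gamma(2X)-\Gamma(X)\big)^{1/2}+\sqrt{\log X}\Big)+C .
\]
By Young's inequality, $\Gamma(X)\le\frac12\Gamma(2X)+C_1(\Gamma(2X)-\Gamma(X))+C\log X$. Hence
\[
\Gamma(X)\le\frac{C_1+\frac12}{C_1+1}\,\Gamma(2X)+C\log X .
\]
For fixed $\ep$, the function $\Gamma$ is bounded. Iterating gives $\Gamma(X)\le C\log X$, uniformly in $\ep$.

\smallskip\noindent 2. \emph{Supersonic far field.}
Let $p_\tau$ be the first component of $-\Q_\tau^\circ$. Now $m_\infty<0$ in \eqref{quad}, and $\Q_\tau\to\Q_*$ smoothly near $U_\infty$. So we can fix $\delta_0$ such that, for all small $\tau$,
\begin{equation}\label{ptau}
p_\tau\ge c_0\sd^2-C_\tau\mathbf 1_\cB,
\end{equation}
with $c_0$ independent of $\tau$. Let $\cA(X)$ be the area of $\{|x|<X,\ U\in\cB\}$. Fix one small $\tau$, and test \eqref{dec} for $\Q_\tau^\circ$ with $\max(-X,\min(x,X))$. This gives $|\int_{|x|<X}p_\tau|\le CX$. Therefore
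\begin{equation}\label{L2}
\int_{|x|<X}\sd^2\le C\big(X+\cA(X)\big).
\end{equation}

Suppose that $\cA(2X)\le2X$. Take $\chi=\chi(x)$ equal to $1$ for $|x|\le X$ and to $0$ for $|x|\ge2X$. By \eqref{L2}, $\mathcal J\le CX$ for each pair of entropies in $\cE^\circ$. Proposition \ref{p:det} and \eqref{detineq} then give, for every $\delta>0$,
\begin{equation}\label{area}
\cA(X)\le\int\chi^2(\mathcal D+\delta\sd^4)\le C\delta X+C_\delta X^{1/2},
\end{equation}
where $C$ does not depend on $\delta$. Fixing $\delta$ small, we deduce $\cA(X)\le X$ provided $X\ge X_0$, with $X_0$ independent of $\ep$.

The inequality $\cA(X)\le X$ is trivial for $X\ge\pi r^2$. By downward induction over dyadic scales, it holds for all $X\ge X_0$. With \eqref{L2}, this proves the first supersonic bound. Moreover, \eqref{area} now holds for all $\delta$ and all $X\ge X_0$. Thus $\cA(X)=o(X)$ uniformly in $\ep$.

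\smallskip\noindent 3. \emph{The upstream limit.}
Choose $x_0$ with $O\subset\{x>x_0\}$. Use \eqref{bal} for $\Q_\tau^\circ$ with $\varphi=\min(X,(x_0-x)_+)$. There is no boundary term. By \eqref{tau1}, the interior production is at least $\mu-C\ell_\tau\mu\ge-C\ell_\tau\mu$. Hence
\[
\int_{x_0-X<x<x_0}p_\tau\le CX\omega(\tau)+C_\tau .
\]
By \eqref{ptau} and Step 2,
\[
\limsup_{X\to\infty}\ \sup_\ep\ X^{-1}\int_{-X<x<0}\sd^2\le C\omega(\tau).
\]
Let $\tau\to0$ and use \eqref{omega}. \qed

\subsection{Proof of Proposition \ref{p:tight}}
Define
\[
\Phi(X)=\limsup_{\tau\to0}\,\limsup_{\ep\to0}\int_{\Omega\cap B_X}q^2|e^{i\tau\zeta}-1|^2 .
\]
The integrand is $O(\tau^2)$ where $U\notin\cB$. By Proposition \ref{p:far}, the set $\{U\in\cB\}\cap B_X$ has area at most $CX$. Hence $\Phi(X)\le CX$.

Let $\tau_0$ and $\delta'$ be the numbers $\tau_a$ and $\delta_a$ of Proposition \ref{p:pos} for $a=0$. For $z\in\{0,i\tau_0\}$, put
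\[
\V_z=\R_{z+i\tau}-\R_z=(e^{i\tau\zeta}-1)\R_z+O(\tau).
\]
By \eqref{pos},
\[
[\V_0]-\delta'[\V_{i\tau_0}]\ge c_0\,q^2|e^{i\tau\zeta}-1|^2-C\tau .
\]
By Proposition \ref{p:reg} and \eqref{mult}, these entropies satisfy $|B|+|B_\vt|+\vr^\kappa|A|+\vr^\kappa|A_\vt|\le C\ell_\tau$ and $|\Z|\le Cq\ell_\tau$. So the corresponding measures in \eqref{dec} have $\|\sm\|\le C\omega(\tau)$.

Apply \eqref{detineq} to the real and imaginary parts of $\V_z$, with $\chi=1$ on $B_X$ and supported in $\overline B_{2X}$. By the Cauchy--Schwarz inequality on $\{U\in\cB\}$,
\[
\mathcal J\le C\tau X^2+C\Big(X\int_{\Omega\cap B_{2X}}q^2|e^{i\tau\zeta}-1|^2\Big)^{1/2}.
\]
Letting $\ep\to0$ and then $\tau\to0$, we obtain
\[
\Phi(X)\le CX^{-1/4}\,\Phi(2X)^{3/4}.
\]
Starting from $\Phi(X)\le CX$, three applications give $\Phi(X)\le CX^{-5/32}$. Since $\Phi$ is nondecreasing, $\Phi\equiv0$.

Finally, if $|\vt|\ge4/\tau_1$, the mean of $|e^{i\tau\zeta}-1|^2$ over $0<\tau<\tau_1$ is at least $\frac14$. Average over $\tau$, use Fatou's lemma for the upper limit in $\ep$, and let $\tau_1\to0$. This gives \eqref{tight}. \qed

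\section{Existence of Global Entropy Solutions}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U^\ep$ be the solutions from Proposition \ref{p:visc}, along a sequence $\ep\to0$. We pass to the limit in three steps.

\smallskip\noindent 1. \emph{Convergence.}
Murat's lemma \cite{Murat} states that a sequence bounded in $W^{-1,\infty}_\loc$ is pre-compact in $H^{-1}_\loc$ if it is the sum of a sequence pre-compact in $H^{-1}_\loc$ and a bounded sequence of measures. By \eqref{dec}, this applies to $\div\Q(U^\ep)$ for each $\Q\in\cE$.

Theorem \ref{thm:cc} and Proposition \ref{p:tight} now give a subsequence along which $U^\ep\to U$ almost everywhere in $\hat S$, and $q^\ep\to0$ almost everywhere on $\{U=*\}$. On that set we put $q=\vt=0$. Then $\bu^\ep$, $\vr^\ep\bu^\ep$, $\Q_\tau(U^\ep)$, and $\Q(U^\ep)$ for $\Q\in\cE$, converge boundedly almost everywhere to their values at $(q,\vt)$.

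By \eqref{diss}, we may also assume that $T^\ep\to T$ weakly-$*$ in $L^\infty(\partial O)$. Likewise, the measure with density $\mu^\ep$ on $D$ and $G^\ep$ on $\partial O$ converges weakly-$*$ to a finite measure $\bar\mu\ge0$ on $\overline\Omega$.

\smallskip\noindent 2. \emph{The equations and the entropy conditions.}
By \eqref{diss}, $\ep\nabla\sigma^\ep$ and $\ep\nabla\vt^\ep$ tend to zero in $L^2$. So \eqref{visc} gives condition (i) of Definition \ref{def}. Identity \eqref{bal} for $\Q\in\cE$, with test functions supported in $\Omega$, gives (iii).

For (ii), fix $\varphi\in C^1_c(\mathbb R^2)$ and use \eqref{bal} for $\Q_\tau$. Recall that $\vt T-\bu\cdot\bn=\vt_wT+G$. By \eqref{tau1}, \eqref{tau2} and \eqref{omega},
\[
\Big|\int_\Omega\Q_\tau(U^\ep)\cdot\nabla\varphi+\int_D\varphi\mu^\ep+\int_{\partial O}\varphi\,(\vt_wT^\ep+G^\ep)\Big|
\le C_\varphi\,\omega(\tau)+C_{\varphi,\tau}\,\ep^{1/2}.
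\]
Letting $\ep\to0$ and then $\tau\to0$ proves (ii).

\smallskip\noindent 3. \emph{Far field and symmetry.}
We have $|\bu^\ep-\bu_\infty|\le C\sd(U^\ep)$. So \eqref{farsub} and \eqref{farsup} follow from Proposition \ref{p:far} and Fatou's lemma. Symmetry of the approximate solutions passes to the limit. Using test functions that are even in $y$ in (i) gives the slip condition on the flat wall.
\end{proof}

\end{document}
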